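# Bounded excess entropy and the Bernoulli property of equilibrium states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every equilibrium state produced by the specification theorems of Bowen, Franco and Climenhaga–Thompson is Bernoulli up to a period. This holds for arbitrary homeomorphisms and continuous flows on compact metric spaces, and specification is needed at only one scale. The proof rests on a new result in abstract ergodic theory: an ergodic system of finite entropy is the product of a Bernoulli shift and a rotation if and only if its long orbit segments have accurate descriptions that share a bounded amount of information with their past. We also obtain local product structure and the Bernoulli property for several classes of geodesic flows.

## 1. Introduction

### Previous results

Bowen [B2] proved that an expansive homeomorphism with specification has a unique equilibrium state for each potential with bounded distortion. Franco [Fr] treated flows. Climenhaga and Thompson [CT] showed that non-uniform versions of these hypotheses suffice; see also [PYY]. We ask whether these measures are Bernoulli.

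The best general results that I know give the weaker K-property. They are due to Ledrappier [Le] in Bowen's setting, to Call and Thompson [CaT, Ca] for special orbit decompositions, and to Wang [Wa] in the general non-uniform framework.

Proofs of the Bernoulli property have used additional structure: a symbolic presentation [Cl1], countable Markov partitions for smooth systems [LLS, ALP], or a geometric product structure together with the Ornstein–Weiss argument [OW, CaT]. In particular, Call, Constantine, Erchenko, Sawyer and Work [CCESW2] proved local product structure for geodesic flows on flat cone surfaces and rank one manifolds, and the Bernoulli property for the former. They require the potential to be locally constant near the singular set. Wu [Wu1, Wu2] has related results for manifolds under other hypotheses.

A very recent preprint of Austin [Au2] relates Bernoullicity of unique equilibrium measures to differentiability of the pressure. I have not had access to its full text and cannot exclude an overlap, most plausibly for expansive systems in discrete time. Nothing from it is used here.

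### The abstract theorem

Logarithms are natural. We regard a finite partition as a random variable.

**Definition.** An automorphism $T$ of a standard probability space $(X,\mu)$ has *bounded excess* if, for every finite partition $\xi$ and every $\delta>0$, there is $C<\infty$ such that for infinitely many $n$ some finite partition $Q$ satisfies
$$
H(\xi\circ T^i\mid Q)\le\delta\quad(0\le i<n),\qquad H(Q)-h(T^n,Q)\le C. \tag{1}
$$

A *rotation* is a translation of a compact metrizable abelian group with Haar measure. Bernoulli systems and rotations may be trivial.

**Theorem A.** *An ergodic automorphism of finite entropy has bounded excess if and only if it is isomorphic to the product of a Bernoulli shift and a rotation.*

Two precedents are Bradley's theorem that a mixing process with finite information between past and future is weak Bernoulli [Br], and Ferenczi's characterization of rotations by bounded complexity [Fe]. In Theorem A no mixing is assumed, and the partitions $Q$ for different $n$ may be unrelated. This lets us verify (1) by counting orbits.

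### Equilibrium states

Let $\mathbb T$ be $\mathbb Z$ or $\mathbb R$, and let $(f_t)_{t\in\mathbb T}$ be a continuous action on a compact metric space $(X,d)$. Let $\varphi$ be a continuous potential with finite pressure $P$. Write $\Phi_t$ for its Birkhoff sum or integral over $[0,t)$, and put
$$
d_t(x,y)=\sup_{0\le u<t}d(f_ux,f_uy),\qquad \Gamma_\varepsilon(x)=\{y: d(f_ux,f_uy)\le\varepsilon\text{ for all }u\in\mathbb T\}.
$$
For $Y\subset X$ define
$$
\Lambda_t(Y,r)=\sup_E\sum_{x\in E}e^{\Phi_t(x)},\qquad Z_t(Y,\gamma)=\inf_{\mathcal U}\sum_{A\in\mathcal U}\sup_Ae^{\Phi_t}.
$$
Here $E$ ranges over subsets of $Y$ whose points are at mutual $d_t$-distance greater than $r$. The family $\mathcal U$ ranges over finite covers of $Y$ by closed sets of $d_t$-diameter at most $\gamma$. We call the last sum the *weight* of $\mathcal U$.

The system is *entropy expansive* if, for some $\varepsilon>0$, every $\Gamma_\varepsilon(x)$ has zero topological entropy. A measure is *almost expansive at scale $\varepsilon$* if almost every $x$ satisfies $\Gamma_\varepsilon(x)=\{x\}$ (for maps), or $\Gamma_\varepsilon(x)\subset f_{[-s,s]}x$ for some $s=s(x)$ (for flows).

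An invariant measure is *Bernoulli up to a period* if the system is isomorphic to the product of a Bernoulli shift or flow and a single periodic orbit. If it is also weakly mixing, it is Bernoulli.

**Theorem B.** *Let $f$ be an entropy expansive homeomorphism with $\liminf_n e^{-nP}\Lambda_n(X,r)<\infty$ for every $r>0$. Then every ergodic equilibrium state is the product of a Bernoulli shift and a rotation.*

**Theorem C.** *Let $\mu$ be an ergodic equilibrium state of a homeomorphism or flow, almost expansive at scale $\varepsilon$. If $\limsup_t e^{-tP}Z_t(X,\gamma)<\infty$ for one $\gamma<\varepsilon/8$, then $\mu$ is Bernoulli up to a period.*

For a collection of orbit segments $\mathcal C\subset X\times\mathbb T_{\ge0}$, put $\mathcal C_t=\{x:(x,t)\in\mathcal C\}$ and $P(\mathcal C,\delta)=\limsup_t t^{-1}\log\Lambda_t(\mathcal C_t,\delta)$. For maps let $[\mathcal C]=\mathcal C$. For flows let $[\mathcal C]$ consist of the pairs $(x,n)$, with $n\ge0$ an integer, such that $(f_{-a}x,n+a+b)\in\mathcal C$ for some $a,b\in[0,1]$.

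**Theorem D.** *Let $\varepsilon>32\delta>0$, and let $\mathcal D,\mathcal P,\mathcal G,\mathcal S$ be collections of orbit segments. Suppose that each $(x,t)\in\mathcal D$ splits as $t=p+g+s$, with $(x,p)\in\mathcal P$, $(f_px,g)\in\mathcal G$ and $(f_{p+g}x,s)\in\mathcal S$. Assume:*

1. *There are $t_0,\tau$ such that, for any $(x_1,t_1),\dots,(x_k,t_k)\in\mathcal G$ with $t_j\ge t_0$, there are $y\in X$ and times $s_1=0,s_2,\dots,s_k$ with $0\le s_{j+1}-s_j-t_j\le\tau$ and $d_{t_j}(f_{s_j}y,x_j)<\delta$.*
2. *$K:=\sup\{|\Phi_t(x)-\Phi_t(y)|:(x,t)\in\mathcal G,\ d_t(x,y)<\delta\}<\infty$.*
3. *$P(\mathcal D^c\cup[\mathcal P]\cup[\mathcal S],\delta)<P$.*
4. *Every ergodic equilibrium state is almost expansive at scale $\varepsilon$.*

*Then every ergodic equilibrium state is Bernoulli up to a period.*

These hypotheses hold in the settings of [CT, Theorems A and 2.9] and their versions for homeomorphisms, where the equilibrium state exists and is unique. So the Bernoulli property follows whenever that measure is known to be weakly mixing. For example, by [Le], the equilibrium states in Bowen's original theorem are Bernoulli. The period cannot be omitted, as constant-roof suspensions of a full shift show.

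**Corollary E.**

1. *Consider the geodesic flow on a closed flat surface of genus at least two with cone angles greater than $2\pi$, or on a closed rank one manifold of nonpositive curvature. For every Hölder potential with $P(\mathrm{Sing},\varphi)<P$, the equilibrium state has local product structure and is Bernoulli.*
2. *Let a group that is not virtually cyclic act freely and geometrically, with a rank one axis, on a proper, geodesically complete CAT(0) space. The measure of maximal entropy of the quotient geodesic flow is Bernoulli, unless the space is a tree with all edge lengths in some $c\mathbb Z$.*
3. *For every manifold without conjugate points in the class $\mathcal H$ of Climenhaga–Knieper–War [CKW], in any dimension, the measure of maximal entropy is Bernoulli.*

Local product structure means local absolute continuity with respect to a product measure, as defined in [CCESW2]. We do not claim the two-sided density bounds proved there for the special potentials. The Bernoulli assertion for manifolds in part 1 is already in [ALP], and part 3 for surfaces is in [CKW].

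## 2. Tools

We use the following standard facts [Gl, Or].

**(F1)** On compact metric spaces, relative entropy $D(\cdot\|\cdot)$ and mutual information are lower semicontinuous under weak convergence. Finite relative entropy implies absolute continuity.

**(F2)** Given $x\sim\mu$, to *resample $x$ over* a partition or $\sigma$-algebra $\mathcal A$ is to choose $y$ with law $\mu(\cdot\mid\mathcal A)(x)$. Then $y\sim\mu$, and $x,y$ lie in the same atom. Different resamplings are taken independently given $x$. If $y,z$ are resampled over $\mathcal A\vee\mathcal C$ and $\mathcal B\vee\mathcal C$, the data processing inequality gives $I(y;z\mid\mathcal C)\le I(\mathcal A;\mathcal B\mid\mathcal C)$.

**(F3)** Let $\Pi$ be the Pinsker $\sigma$-algebra of an automorphism $T$, not necessarily ergodic. It is the same for all nonzero powers of $T$, and for all nonzero times of a flow. For finite partitions,
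$$
h(T^n,Q\mid\Pi)=h(T^n,Q),\qquad \bigcap_L\big(\Pi\vee\sigma(\xi\circ T^i:i\ge L)\big)=\Pi .
$$

**(F4)** For laws on words of a fixed length, let $W$ be the least expected number of differing letters under a coupling. This is the unnormalized $\bar d$-metric, and it is convex. Write $\mathcal L$ for "law". Coupling one block at a time gives
$$
W\Big(\mathcal L(V^0,\dots,V^{M-1}),\bigotimes_j\rho_j\Big)\le\sum_j\mathbb E\,W\big(\mathcal L(V^j\mid V^0,\dots,V^{j-1}),\rho_j\big).
$$

**(F5)** Put $a_i=\xi\circ T^i$. The partition $\xi$ is *very weak Bernoulli over* an invariant $\sigma$-algebra $\mathcal A$ if
$$
\liminf_N\frac1N\,\mathbb E\,W\big(\mathcal L(a_{[0,N)}\mid\mathcal A,a_{<0}),\ \mathcal L(a_{[0,N)}\mid\mathcal A)\big)=0 .
$$
Suppose $T$ is ergodic with finite entropy and every finite partition has this property. Then $T$ is the product of the factor $\mathcal A$ and a Bernoulli shift. This is due to Ornstein for trivial $\mathcal A$ and to Thouvenot in general; see [Th] and [AGTW, §1].

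We also need a stable form of Marton's inequality [Ma]. Averaged inequalities of this kind are central in [Au1].

**Lemma 1.** *Let $V$ be a random word divided into $k$ blocks of length at most $\ell$. Let $\rho$ be a law under which the blocks are independent. For any random variable $R$,*
$$
\mathbb E\,W(\mathcal L(V\mid R),\rho)\le W(\mathcal L(V),\rho)+\ell\sqrt{kI(V;R)/2}.
$$

*Proof.* Couple $V'\sim\rho$ optimally to $V$, independently of $R$ given $V$. Then
$$
\mathbb E\,W(\mathcal L(V\mid R),\mathcal L(V'\mid R))\le W(\mathcal L(V),\rho).
$$
Marton's inequality, with blocks as letters, gives $W(\nu,\rho)\le\ell\sqrt{kD(\nu\|\rho)/2}$ for every $\nu$. Apply it to $\nu=\mathcal L(V'\mid R)$. Jensen's inequality finishes the proof, since $\mathbb E D(\nu\|\rho)=I(V';R)\le I(V;R)$. ∎

## 3. Proof of Theorem A

Assume that $T$ has bounded excess. Ergodicity is not needed until Proposition 4.

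Let $\theta:X\to[0,1]$ generate $\Pi$. Fix $\xi$, put $a_i=\xi\circ T^i$, and let $\mu_I^\theta$ be the law of $a_I$ given $\theta$.

Suppose $Q$ satisfies (1), and put $R=(Q\circ T^{-jn})_{j\ge1}$. By (F3) and the chain rule,
$$
I(Q;\theta)+I(Q;R\mid\theta)=H(Q)-h(T^n,Q)\le C. \tag{2}
$$
Let $V_i$ be a most likely value of $a_i$ given $Q$. Every probability vector $p$ satisfies $1-\max p\le H(p)$. Hence
$$
\mu(V_i\ne a_i)\le\delta\qquad(0\le i<n). \tag{3}
$$

We first show that a name can be cut into two independent pieces at sublinear cost.

**Lemma 2.** *For every $\eta>0$ there is $L$ such that all adjacent finite intervals $I,J\subset\mathbb Z$ satisfy*
$$
\mathbb E\,W(\mu^\theta_{I\cup J},\mu^\theta_I\otimes\mu^\theta_J)\le\eta(|I|+|J|)+L .
$$

*Proof.* Take $\delta=\eta/3$, and $C,n,Q$ as in (1). Resample $x$ over $\Pi\vee Q$ and over $\Pi\vee(Q\circ T^{-n})$. Let $a^+$ and $a^-$ be the two-sided $\xi$-names of the resulting points. Given $\theta$, each of $a,a^+,a^-$ has law $\mu^\theta_{\mathbb Z}$. By (3), (2) and (F2),
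$$
\Pr(a_i\neq a_i^+)\le2\delta\ \ (0\le i<n),\qquad \Pr(a_i\ne a_i^-)\le2\delta\ \ (-n\le i<0),\qquad I(a^+;a^-\mid\theta)\le C.
$$

Pass to a weak limit of the laws of $(\theta,a,a^+,a^-)$ as $n\to\infty$. The first two bounds now hold for all $i\ge0$ and all $i<0$, respectively. The third persists by (F1), because it bounds a relative entropy with respect to the fixed measure $\int\delta_\theta\otimes\mu^\theta_{\mathbb Z}\otimes\mu^\theta_{\mathbb Z}$. In the limit, therefore, $\mathcal L(a^+\mid\theta,a^-)$ almost surely has a density with respect to $\mu^\theta_{\mathbb Z}$.

Apply (F3) and the reverse martingale theorem to the countably many cylinder sets. For almost every $\theta$ we get
$$
\mathbb E_{\mu^\theta_{\mathbb Z}}[g\mid a_{\ge L}]\longrightarrow\int g\,d\mu^\theta_{\mathbb Z}\quad\text{in }L^1(\mu^\theta_{\mathbb Z})
$$
for all cylinder functions $g$, and hence for all integrable $g$. Use this for the densities just obtained. By dominated convergence there is $L$ with
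$$
\mathbb E\,\big\|\mathcal L(a^+_{\ge L}\mid\theta,a^-)-\mu^\theta_{[L,\infty)}\big\|_{\rm TV}\le\delta .
$$

Since $\Pi$ is invariant, we may assume that $I$ ends at $-1$ and $J$ begins at $0$. The expected $W$-distance from $\mathcal L(a_I^-,a_J^+\mid\theta)$ to $\mu_I^\theta\otimes\mu_J^\theta$ is at most $L+\delta|J|$. Its expected distance to $\mu^\theta_{I\cup J}$ is at most $2\delta(|I|+|J|)$. Add these bounds. ∎

**Proposition 3.** *Every finite partition $\xi$ is very weak Bernoulli over $\Pi$.*

*Proof.* Fix $\delta>0$, and let $C$ be as in (1).

*Step 1: conditioning on $R$ barely changes a long block.* Choose $k$ with $\sqrt{2C/k}\le\delta$. For large $n$, split $[0,n)$ into intervals $I_1,\dots,I_k$ of length at most $2n/k$, and put $\rho^\theta=\bigotimes_j\mu^\theta_{I_j}$. Apply Lemma 2 a total of $k-1$ times with $\eta=\delta/(2k)$. For all large $n$,
$$
\mathbb E\,W(\mu^\theta_{[0,n)},\rho^\theta)\le\delta n .
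$$
Fix such an $n$ for which a partition $Q$ as in (1) exists, and put $V=(V_0,\dots,V_{n-1})$. By (3), $\mathbb E\,W(\mathcal L(V\mid\theta),\rho^\theta)\le2\delta n$. By (2), $I(V;R\mid\theta)\le C$.

Lemma 1 applied given $\theta$, followed by Jensen's inequality, now gives $\mathbb E\,W(\mathcal L(V\mid\theta,R),\rho^\theta)\le3\delta n$. Thus
$$
\mathbb E\,W\big(\mathcal L(V\mid\theta,R),\mu^\theta_{[0,n)}\big)\le4\delta n. \tag{4}
$$

*Step 2: arbitrarily many blocks are nearly independent.* Put $V^j=V\circ T^{jn}$ and $\sigma_M^\theta=\bigotimes_{0\le j<M}\mu^\theta_{[jn,(j+1)n)}$. The words $V^0,\dots,V^{j-1}$ are functions of $R\circ T^{jn}$. Invariance, convexity and (4) give
$$
\mathbb E\,W\big(\mathcal L(V^j\mid\theta,V^0,\dots,V^{j-1}),\mu^\theta_{[jn,(j+1)n)}\big)\le4\delta n .
$$
By (F4) and (3), for every $M$,
$$
\mathbb E\,W(\mu^\theta_{[0,Mn)},\sigma_M^\theta)\le5\delta Mn. \tag{5}
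$$
This is a relative form of Shields's almost block independence [Sh].

*Step 3: conditioning on the true past.* By (F3),
$$
C_M:=I(a_{[0,Mn)};a_{<0}\mid\theta)\le H(a_{[0,Mn)})-Mn\,h(T,\xi)=o(M).
$$
Apply Lemma 1 given $\theta$, with the product law $\sigma_M^\theta$, and use (5) twice. This yields
$$
\mathbb E\,W\big(\mathcal L(a_{[0,Mn)}\mid\theta,a_{<0}),\mu^\theta_{[0,Mn)}\big)\le10\delta Mn+n\sqrt{MC_M/2}.
$$
For large $M$ the right side is at most $11\delta Mn$. Since $\delta$ was arbitrary, the proposition follows. ∎

**Proposition 4.** *If $T$ is ergodic, its Pinsker factor is a rotation.*

*Proof.* Let $\xi$ be $\Pi$-measurable, and fix $\delta$ and the corresponding $C$. Given a finite set $F\subset\mathbb N$, take $n>\max F$ in (1). By (2),
$$
H(a_F)=I(a_F;Q)+H(a_F\mid Q)\le C+\delta|F|.
$$
So all sequence entropies of the Pinsker factor vanish. By Kushnirenko's theorem [Ku], this is equivalent to discrete spectrum. The Halmos–von Neumann theorem then identifies the factor with a rotation. ∎

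*Proof of Theorem A.* Propositions 3 and 4 and (F5) give the forward implication.

Conversely, let $T$ be the product of a Bernoulli shift with finite independent generator $\beta$ and a rotation $U$. Given $\xi$ and $\delta$, choose $L$ and a finite partition $\kappa$ of the group with $H(\xi\mid\beta_{[-L,L]}\vee\kappa)\le\delta/2$. The translates of $\kappa$ form a compact set in the entropy metric. So there is a finite partition $\kappa'$ with $H(\kappa\circ U^i\mid\kappa')\le\delta/2$ for all $i$. Then $Q=\beta_{[-L,n+L)}\vee\kappa'$ satisfies (1) for every $n$, with $C=2LH(\beta)+H(\kappa')$. ∎

## 4. From counting to entropy

Return to the topological setting, and write $h=h_\mu(f_1)$. We use the following theorem; see [B1, Theorem 3.5] and [CT, Theorem 3.2 and Proposition 3.4], applied to $f_t$, its ergodic components, and the metric $d_t$.

**(F6)** Suppose the system is entropy expansive at scale $\varepsilon$, or $\mu$ is almost expansive at scale $\varepsilon$. Then every finite Borel partition $Q$ of $d_t$-diameter less than $\varepsilon$ satisfies $H(Q)\ge h_\mu(f_t,Q)=th$.

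**Lemma 5.** *(a) $Z_t(Y,2r)\le e\,\Lambda_t(Y,r)$.*

*(b) If $\mu$ is an equilibrium state, there is a finite Borel partition $Q$ of $d_t$-diameter at most $\gamma$ with*
$$
H(Q)\le th+\log\big(e^{-tP}Z_t(X,\gamma)\big)+1.
$$

*Proof.* Write $B_t(x,r)$ for the closed $d_t$-ball.

(a) Successively choose $x_j\in Y\setminus\bigcup_{i<j}B_t(x_i,r)$ with $\Phi_t(x_j)$ within $1$ of the supremum over that set. Compactness makes the process stop. The sets $B_t(x_j,r)\cap\{\Phi_t\le\Phi_t(x_j)+1\}$ cover $Y$ and have weight at most $e\Lambda_t(Y,r)$.

(b) Take a cover of weight at most $eZ_t(X,\gamma)$, and make its members disjoint to obtain $Q$. By Jensen's inequality,
$$
H(Q)+t\int\varphi\,d\mu\le\log\sum_{A\in Q}\sup_Ae^{\Phi_t}.
$$
Now use $P=h+\int\varphi\,d\mu$. ∎

**Lemma 6.** *For each finite partition $\xi$ and $\delta>0$ there is $\alpha>0$ such that any random points $w,w'\sim\mu$ with $\mathbb E\,d(w,w')\le\alpha$ satisfy $H(\xi(w)\mid\xi(w'))\le\delta$.*

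*Proof.* Choose compact subsets of the atoms with total measure at least $1-\eta$, and let $r>0$ be their least mutual distance. Then $\Pr(\xi(w)\ne\xi(w'))\le2\eta+\alpha/r$. Take $\eta$ and then $\alpha$ small, and apply Fano's inequality. ∎

*Proof of Theorem B.* Given $\xi$ and $\delta$, take $\alpha$ from Lemma 6, smaller than the expansivity scale. By Lemma 5 and (F6), for infinitely many $n$ there is a partition $Q$ of $d_n$-diameter at most $\alpha$ with $H(Q)-h(f^n,Q)\le C$. Resample $x$ over $Q$ to get $y$. Since $x,y$ are independent given $Q$,
$$
H(\xi\circ f^i\mid Q)\le H(\xi(f^ix)\mid\xi(f^iy))\le\delta\qquad(0\le i<n).
$$
So Theorem A applies. ∎

## 5. One scale suffices: proof of Theorem C

By Lemma 5, for all large $t$ there are partitions $Q_t$ with
$$
\operatorname{diam}_{d_t}Q_t\le\gamma,\qquad H(Q_t)\le th+C. \tag{6}
$$
We must make these descriptions arbitrarily accurate at bounded cost. For flows, the difficulty is that two orbits in one atom may drift back and forth relative to each other in the flow direction.

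We may assume that $\mu$ is not carried by a periodic orbit, so almost every point is aperiodic. The Borel sets $\{x:\Gamma_\varepsilon(x)\subset f_{[-s,s]}x\}$ are invariant, so one of them has full measure. Fix this $s$, with $s=0$ for maps. Call the aperiodic points of this set *good*.

Let $\Delta(x,y)$ be the least $u\in[-s,s]$ minimizing $d(f_ux,y)$, and put $\Delta_t(x,y)=\Delta(f_tx,f_ty)$. These functions are bounded and Borel. If $x$ is good and $y\in\Gamma_\varepsilon(x)$, then $y=f_{\Delta(x,y)}x$. The minimizer is then unique, so $\Delta$ is continuous at $(x,y)$.

An *$r$-shadowing pair* is a pair of random points $x,y\sim\mu$ such that, almost surely, $d(f_tx,f_ty)\le r$ for all $t\ge0$.

**Lemma 7.** *Fix $v\in\mathbb T$. As $t\to\infty$, the following quantities tend to zero, uniformly over triples $(x,y,w)$ whose pairs are all $\varepsilon$-shadowing:*

*(a) $\mathbb E\,d(f_{t+\Delta_t(x,y)}x,f_ty)$;*

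*(b) $\mathbb E|\Delta_{t+v}(x,y)-\Delta_t(x,y)|$;*

*(c) $\mathbb E|\Delta_t(x,y)+\Delta_t(y,w)-\Delta_t(x,w)|$.*

*Proof.* Take any sequence of such triples and times $t_j\to\infty$. Apply $f_{t_j}$ to the $j$th triple and pass to a weak limit. The limit has marginals $\mu$, and its three orbits stay $\varepsilon$-close for all time. So its points are almost surely good and lie on one aperiodic orbit. At such a triple the three bounded integrands, with $t=0$, vanish and are continuous. Their expectations therefore tend to zero. ∎

The next lemma controls all shadowing pairs by a single measure.

**Lemma 8.** *There is a probability measure $m$ on $X\times X$ with the following property. Every $\gamma$-shadowing pair $(x,x')$ extends to a triple $(x,x',y)$ such that $(x,y)$ is $\gamma$-shadowing and*
$$
\max\{\mathbb E\,g(x,y),\ \mathbb E\,g(x',y)\}\le M\int g\,dm+\frac{C+\log2}{\log M} \tag{7}
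$$
*for all Borel $g:X\times X\to[0,1]$ and all $M>1$.*

*Proof.* Fix a large $t$, and put $b(x)=\mu(B_t(x,2\gamma))$. Successively choose $x_j$ outside $\bigcup_{i<j}B_t(x_i,4\gamma)$, with $b(x_j)$ at least half the supremum of $b$ there. The process stops, and the sets
$$
A_j=B_t(x_j,4\gamma)\setminus\bigcup_{i<j}B_t(x_i,4\gamma)
$$
form a partition of $d_t$-diameter at most $8\gamma<\varepsilon$. We have $b\le2b(x_j)$ on $A_j$. Also $\sum_jb(x_j)\le1$, because the balls $B_t(x_j,2\gamma)$ are disjoint. By (F6) and Jensen's inequality,
$$
th\le H(\{A_j\})\le-\sum_j\mu(A_j)\log b(x_j)\le\log2-\int\log b\,d\mu. \tag{8}
$$

Let $m_t=\int\delta_x\otimes\mu(\cdot\mid B_t(x,2\gamma))\,d\mu(x)$. Fix a sequence $t\to\infty$ along which $m_t$ converges weakly, and call the limit $m$.

Given $(x,x')$, choose $y$ with law $\mu(\cdot\mid Q_t(x))$. Since $Q_t(x)\subset B_t(x',2\gamma)$, the ratio $D=b(x')/\mu(Q_t(x))$ is at least $1$. By (6) and (8),
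$$
\mathbb E\log D=H(Q_t)+\int\log b\,d\mu\le C+\log2 .
$$
Hence $\Pr(D>M)\le(C+\log2)/\log M$. When $D\le M$, the conditional law of $y$ is at most $M\mu(\cdot\mid B_t(x',2\gamma))$. The same argument applies with $x$ in place of $x'$. This proves (7) with $m_t$ in place of $m$.

Pass to a weak limit of the triples along a further subsequence. Then $(x,y)$ is $\gamma$-shadowing and (7) holds for continuous $g$. It extends to Borel $g$ by approximation in $L^1$ of the sum of the three measures involved. ∎

**Lemma 9.** *For every $\alpha>0$ there is $r>0$ such that every $\gamma$-shadowing pair with $d(x,x')\le r$ almost surely satisfies $\mathbb E\,d(f_tx,f_tx')\le\alpha$ for all $t\ge0$. The same holds with time reversed.*

*Proof.* Suppose not. Then there are $\gamma$-shadowing pairs $(x_j,x_j')$ with $d(x_j,x_j')\le1/j$, and times $t_j$ with $\mathbb E\,d(f_{t_j}x_j,f_{t_j}x_j')>\alpha$. Uniform continuity forces $t_j\to\infty$. By Lemma 7(a), we reach a contradiction once we show
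$$
\mathbb E|\Delta_{t_j}(x_j,x_j')|\to0. \tag{9}
$$
For maps $\Delta=0$, so consider a flow.

The sequence $(\Delta_v)_{v\in\mathbb N}$ is bounded in $L^2(m)$. By weak compactness and Mazur's lemma, there are finite convex combinations $\beta_k$ of $\{\Delta_v:v\ge k\}$ that converge in $L^2(m)$.

Extend any $\gamma$-shadowing pair $(x,x')$ as in Lemma 8. By Lemma 7(c), $\beta_k(x,x')$ differs from $\beta_k(x,y)-\beta_k(x',y)$ by $o(1)$ in $L^1$ as $k\to\infty$, uniformly over pairs. So for $l\ge k$, (7) gives
$$
\mathbb E|(\beta_k-\beta_l)(x,x')|\le o(1)+2M\|\beta_k-\beta_l\|_{L^1(m)}+\frac{4s(C+\log2)}{\log M}.
$$
Let $e_k$ be the supremum of the left side over all pairs and all $l\ge k$. Letting $k\to\infty$ and then $M\to\infty$ shows that $e_k\to0$.

For fixed $t\ge0$, the pair $(f_tx,f_tx')$ is also $\gamma$-shadowing. By Lemma 7(b), $\mathbb E|\beta_l(f_tx,f_tx')-\beta_l(x,x')|\to0$ as $l\to\infty$. Consequently
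$$
\mathbb E|\beta_k(f_tx,f_tx')-\beta_k(x,x')|\le2e_k\qquad\text{for all }t\ge0. \tag{10}
$$

Now fix $k$ and let $j\to\infty$. Since $\beta_k$ is a finite convex combination, Lemma 7(b) gives
$$
\mathbb E|\Delta_{t_j}(x_j,x_j')-\beta_k(f_{t_j}x_j,f_{t_j}x_j')|\to0 .
$$
The laws of $(x_j,x_j')$ converge to the diagonal measure. At almost every point of that measure, $\beta_k$ vanishes and is continuous. Thus $\mathbb E|\beta_k(x_j,x_j')|\to0$. By (10), the upper limit in (9) is at most $2e_k$. Letting $k\to\infty$ proves (9).

We used only (6) and almost expansivity, which are symmetric under time reversal. ∎

**Proposition 10.** *For every $c>0$ in $\mathbb T$, the automorphism $f_c$ has bounded excess.*

*Proof.* Fix $\xi$ and $\delta$. Take $\alpha$ from Lemma 6 for $\delta/2$. Take $r\le\gamma$ from Lemma 9 for $\alpha/4$, in both time directions. Let $\zeta$ be a finite Borel partition of diameter at most $r$. For large $t=nc$ and large $N$, put
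$$
Q^-=Q_N\circ f_{-N},\qquad Q^0=Q_t\vee\zeta\vee(\zeta\circ f_t),\qquad Q^+=Q_N\circ f_t .
$$
By (F6), $H(Q^-\vee Q^0\vee Q^+)\ge(2N+t)h$. Hence, by (6),
$$
\begin{aligned}
I(Q^-;Q^+\mid Q^0)&\le H(Q^-)+H(Q^0)+H(Q^+)-H(Q^-\vee Q^0\vee Q^+)\\
&\le C_1:=3C+2H(\zeta).
\end{aligned}
$$
Resample $x$ over $Q^0\vee Q^+$ to get $y$, and over $Q^0\vee Q^-$ to get $z$. Then $I(z;y\mid Q^0)\le C_1$.

Keep $t$ fixed and let $N\to\infty$. Every weak limit of $(x,y)$ satisfies the hypotheses of Lemma 9. Every weak limit of $(f_tx,f_tz)$ satisfies them with time reversed. The functions $d(f_u\cdot,f_u\cdot)$, $|u|\le t$, are equicontinuous. So we can fix $N$ so large that, for all $0\le u\le t$,
$$
\mathbb E\,d(f_ux,f_uy)\le\alpha/2,\qquad\mathbb E\,d(f_ux,f_uz)\le\alpha/2 .
$$
Put $a_i=\xi(f_{ic}z)$. Lemma 6 gives $H(a_i\mid y)\le\delta/2$ for $0\le i<n$.

Choose indices $i_1,i_2,\dots$ in $[0,n)$, for as long as possible, subject to
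$$
H(a_{i_j}\mid Q^0,a_{i_1},\dots,a_{i_{j-1}})>\delta .
$$
Each choice satisfies $I(a_{i_j};y\mid Q^0,a_{i_1},\dots,a_{i_{j-1}})>\delta/2$. By the chain rule these quantities sum to at most $I(z;y\mid Q^0)\le C_1$. So the process stops after at most $2C_1/\delta$ steps.

Let $Q=Q^0\vee\bigvee_j\xi\circ f_{i_jc}$. Since $z\sim\mu$ and the process has stopped, $H(\xi\circ f_{ic}\mid Q)\le\delta$ for all $0\le i<n$. Finally $h(f_t,Q)=th$ by (F6), so
$$
H(Q)-h(f_t,Q)\le C+2H(\zeta)+2C_1H(\xi)/\delta .
$$
This bound does not depend on $n$. ∎

*Proof of Theorem C.* Some $f_c$ with $c>0$ is ergodic. By Propositions 10 and 4, it has discrete spectrum on $L^2(\Pi)$. By the spectral theorem, so does the whole action. Thus the Pinsker factor is a map $\pi:X\to G$ onto a translation action on a compact abelian group with Haar measure $\nu$. We take $\pi$ equivariant on an invariant set of full measure.

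We claim that $G$ is a single periodic orbit. Resample $x$ over $Q_{2t}$ to get $x'$, and put $w=f_tx$ and $w'=f_tx'$. By (F3), (F6) and (6),
$$
I(\pi w;\pi w')\le I(\Pi;Q_{2t})\le H(Q_{2t})-2th\le C.
$$
Pass to a weak limit of $(w,w')$ as $t\to\infty$. In the limit $w'\in\Gamma_\gamma(w)$, so $w'\in f_{[-s,s]}w$ almost surely. Since the marginals are fixed, Lusin's theorem shows that the laws of $(\pi w,\pi w')$ converge to the image of this limit.

By (F1), that image is absolutely continuous with respect to $\nu\times\nu$. It is carried by pairs lying on a common orbit. So some orbit in $G$ has positive measure. By ergodicity it has full measure, and by recurrence it is periodic. This proves the claim.

If $G$ is a point, Propositions 10 and 3 and (F5) show that $f_1$ is Bernoulli. For flows, this implies that the flow is Bernoulli [Or].

Otherwise, let $c$ now be the least period of $G$. The system is then the suspension with constant height $c$ of an ergodic automorphism $S$. The height generates $\Pi$, and $f_c=S\times\mathrm{id}$. Apply Propositions 10 and 3 to $f_c$ and to partitions of the base. These are independent of the height, so they are very weak Bernoulli for $S$. Hence $S$ is Bernoulli.

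By Ornstein's theorems, $S=B_c$ for a Bernoulli shift or flow $(B_u)_{u\in\mathbb T}$. The map $(y,u)\mapsto(B_uy,u\bmod c)$ identifies the suspension with the product of $(B_u)$ and a periodic orbit. ∎

## 6. Counting under specification: proof of Theorem D

Fix $\gamma$ with $4\delta<\gamma<\varepsilon/8$. By Theorem C, it suffices to prove $Z_t(X,\gamma)=O(e^{tP})$. The argument follows those of [B2] and [CT]. We give it in full because the scales matter.

Put $\rho=(\gamma-4\delta)/5$ and $r=2\delta+2\rho$, so that $\gamma=2r+\rho$. Choose $\eta\in(0,1]$ such that $d(f_ux,x)\le\rho$ for all $x$ and all $u\in\mathbb T$ with $|u|<\eta$. We may take $\tau$ to be an integer.

*Step 1: good segments.* For an integer $m$, let $G_m=\bigcup_{m\le g<m+1}\mathcal G_g$. We show that $\Lambda_m(G_m,r)=O(e^{mP})$.

Let $m\ge\max(t_0,1)$, put $m'=m+\tau+1$, and let $E\subset G_m$ be $r$-separated for $d_m$. Attach to each point of $E$ a segment in $\mathcal G$ with length in $[m,m+1)$. For each $(x_1,\dots,x_k)\in E^k$, hypothesis 1 supplies a point $y$ and times $s_j$. Record the integers $\lfloor s_j/\eta\rfloor$. Since $m\le s_{j+1}-s_j\le m'$, there are at most $B^k$ records, where $B=(\tau+1)/\eta+3$.

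Consider two different tuples with the same record. For some $j$ and some $0\le u<m$, we have $d(f_ux_j,f_ux_j')>r$. Hence $d(f_{s_j+u}y,f_{s_j'+u}y')>2\rho$. Since $|s_j-s_j'|<\eta$, it follows that $d_{km'}(y,y')>\rho$.

By hypothesis 2, $\Phi_{km'}(y)\ge\sum_j\Phi_m(x_j)-kK'$, where $K'=K+(\tau+2)\|\varphi\|_\infty$. Therefore
$$
\Big(\sum_{x\in E}e^{\Phi_m(x)}\Big)^k\le B^ke^{kK'}\Lambda_{km'}(X,\rho).
$$
Take $k$th roots and let $k\to\infty$. This gives $\Lambda_m(G_m,r)\le Be^{K'}e^{m'P}$.

*Step 2: all segments.* For $(x,t)\in\mathcal D$, let $i,m,l$ be the integer parts of $p,g,s$. Then
$$
x\in[\mathcal P]_i,\qquad f_px\in G_m,\qquad f_{t-l}x\in[\mathcal S]_l,\qquad 0\le t-i-m-l<3 .
$$
By Lemma 5(a), hypothesis 3 and Step 1, there are constants $A,\chi>0$ and covers with the following bounds. For length zero we use the cover $\{X\}$, with weight $1$.

| Set | Diameter at most | Weight at most |
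|---|---|---|
| $[\mathcal P]_i$ | $2\delta$ in $d_i$ | $Ae^{i(P-\chi)}$ |
| $G_m$ | $2r$ in $d_m$ | $Ae^{mP}$ |
| $[\mathcal S]_l$ | $2\delta$ in $d_l$ | $Ae^{l(P-\chi)}$ |

Fix also a finite cover $\mathcal U$ of $X$ with $d_3$-diameter at most $\gamma$. Label $x\in\mathcal D_t$ by:

- the integers $i,m,l$ and $\lfloor p/\eta\rfloor$;
- members of the three covers containing $x$, $f_px$ and $f_{t-l}x$;
- members of $\mathcal U$ containing $f_ix$ and $f_{i+m}x$.

Two points with the same label stay $\gamma$-close on $[0,t)$. Indeed, the first and third covers control $[0,i)$ and $[t-l,t)$. The second gives distance at most $2r+\rho=\gamma$ on $[i+1,i+m)$. The cover $\mathcal U$ controls the remaining times. Moreover,
$$
\Phi_t(x)\le\Phi_i(x)+\Phi_m(f_px)+\Phi_l(f_{t-l}x)+3\|\varphi\|_\infty .
$$
Given $i$ and $l$, there are boundedly many values of $m$ and of $\lfloor p/\eta\rfloor$. Covering $\mathcal D_t$ by the closures of the label classes gives
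$$
Z_t(\mathcal D_t,\gamma)\le A'e^{tP}\sum_{i,l\ge0}e^{-\chi(i+l)}=O(e^{tP}).
$$
Finally, $Z_t((\mathcal D^c)_t,\gamma)=O(e^{tP})$ by Lemma 5(a) and hypothesis 3. ∎

## 7. Product structure and geodesic flows

Climenhaga [Cl2] and the authors of [CCESW2] derive product structure from Gibbs estimates. The following statement needs only the entropy bound (6).

**Proposition 11.** *Under the hypotheses of Theorem C, there are random points $x,y,z\sim\mu$ with $\mathcal L(z,y)\ll\mu\times\mu$ such that, almost surely,*
$$
d(f_tx,f_ty)\le\gamma\quad(t\ge0),\qquad d(f_tx,f_tz)\le\gamma\quad(t<0).
$$

*Proof.* Resample $x$ over $Q_t$ to get $y$, and over $Q_t\circ f_{-t}$ to get $z$. By (F2), (F6) and (6), $I(y;z)\le H(Q_t)-h(f_t,Q_t)\le C$. Take a weak limit as $t\to\infty$ and apply (F1). ∎

*Proof of Corollary E, part 1.* The hypotheses of Theorem D are verified at all sufficiently small scales in [CCESW1] and [BCFT]. The equilibrium state $\mu$ has the K-property by [CCESW1] and [CaT]. So it is Bernoulli.

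Section 6 allows us to apply Proposition 11 with $\gamma$ arbitrarily small. Take $\gamma$ so small, compared with the injectivity radius, that $\gamma$-close half-orbits lift to rays at bounded distance.

Let $\Gamma$ be the deck group, and let $x\mapsto\tilde x$ be a Borel choice of lift, with endpoints $\tilde x^\pm$ at infinity. Choose positive weights $c_g$, $g\in\Gamma$, with sum $1$. Define measures on the boundary by
$$
\nu^\pm=\sum_{g\in\Gamma}c_g\,\mathcal L(g\tilde x^\pm),\qquad x\sim\mu .
$$
For the triple in Proposition 11, almost surely $(\tilde x^-,\tilde x^+)=(g\tilde z^-,g'\tilde y^+)$ for some $g,g'\in\Gamma$.

Let $N$ be a $(\nu^-\times\nu^+)$-null set. For all $g,g'$, the event $(g\tilde z^-,g'\tilde y^+)\in N$ is null for $\mu\times\mu$, and hence for $\mathcal L(z,y)$. So almost surely no lift of $x$ has its pair of endpoints in $N$.

The pressure gap and ergodicity give $\mu(\mathrm{Sing})=0$. Thus almost every geodesic bounds no flat strip. Such a geodesic is determined by its Hopf coordinates: its two endpoints, and the Busemann coordinate $u$ based at its backward endpoint. The flow translates $u$. By flow invariance and Fubini's theorem, the lifted measure satisfies
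$$
\tilde\mu\ll\nu^-\times\nu^+\times du .
$$
In a flow box, the forward endpoint parametrizes the unstable leaf. The other two coordinates parametrize the center-stable leaf, and the bracket combines these coordinates. The last display is therefore local product structure. ∎

*Proof of part 2.* Ricks [R2] proved that the measure of maximal entropy is unique, and that its entropy $h$ is the critical exponent of the group $\Gamma$. He also proved that it is mixing outside the stated exception [R1]. So it suffices to verify the hypotheses of Theorem B for $f_1$ and $\varphi=0$.

For small $\varepsilon$, the geodesics in $\Gamma_\varepsilon(x)$ lift to a bounded family of lines parallel to a lift of $x$. The flow preserves distances between such lines. Hence $\Gamma_\varepsilon(x)$ has zero entropy, and $f_1$ is entropy expansive.

Given $r>0$, choose $L$ and $r'>0$ such that lifts that are $r'$-close on $[-L,n+L]$ project to geodesics at $d_n$-distance at most $r$. By convexity of distance, closeness need only be checked at the times $-L$ and $n+L$. Lift each geodesic so that it starts in a fixed compact fundamental set, and record its positions at those two times to accuracy $r'$. For a base point $o$, this gives
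$$
\Lambda_n(X,r)\le A_r\,\#\{g\in\Gamma:d(o,go)\le n+A_r\}
$$
for a constant $A_r$. A non-elementary geometric action on a CAT(0) space with a rank one element has purely exponential orbit growth [Ya]. So the right side is $O(e^{nh})$. ∎

*Proof of part 3.* In [CKW], the hypotheses of [CT, Theorem 2.9] are verified for $\varphi=0$ on a finite cover of the manifold. By Theorem D, the measure of maximal entropy on that cover is Bernoulli up to a period. So for some $c>0$, almost every ergodic component of its time-$c$ map is Bernoulli.

This measure projects to the measure of maximal entropy on the original manifold, which is mixing [CKW]. The time-$c$ map there is ergodic, so it is a factor of almost every one of these components. Factors of Bernoulli shifts are Bernoulli [Or], so the flow is Bernoulli. ∎
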